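# The triangle condition is necessary, and percolation is not mean-field in six or fewer dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bond percolation on a transitive graph with $p_c<1$. We prove that the mean-field bound $\chi(p)\le \mathrm{const.}/(p_c-p)$ implies the triangle condition, which is the converse of a theorem of Aizenman and Newman. On $\mathbb Z^d$ we deduce that this bound holds if and only if $d>6$ and the critical two-point function is asymptotic to $\mathrm{const.}|x|^{2-d}$. In particular, for every $2\le d\le6$, neither the susceptibility nor the critical cluster size distribution obeys its mean-field law. No small parameter is used.

## 1. Introduction

### 1.1. The model and results

Consider Bernoulli bond percolation on an infinite, connected, transitive graph of finite degree $\Delta$, with $p_c<1$. Fix a vertex $o$ and write $C_o$ for its cluster. Let $\tau_p(x,y)=\mathbb P_p(x\leftrightarrow y)$ and $\chi(p)=\mathbb E_p|C_o|$. We are concerned with three conditions:

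- **(S)** $\ \sup_{p<p_c}(p_c-p)\chi(p)<\infty$;
- **(V)** $\ \sup_n n^{1/2}\,\mathbb P_{p_c}(|C_o|\ge n)<\infty$;
- **(T)** $\ \sum_{x,y}\tau_{p_c}(o,x)\tau_{p_c}(x,y)\tau_{p_c}(y,o)<\infty$.

The first two say that cluster sizes behave as on a tree. The third is the triangle condition, which is known to imply them [1, 2, 14].

By percolation on $\mathbb Z^d$ we mean the model with bonds $\{x,y\}$, $0<|x-y|_1\le L$, for any fixed $L\ge1$. The nearest-neighbor model is $L=1$. Our main results are the following two theorems.

**Theorem 1.1.** *Consider percolation on $\mathbb Z^d$.*

*(i) If $2\le d\le6$, then*
$$\limsup_{p\uparrow p_c}\,(p_c-p)\chi(p)=\infty,\qquad \limsup_{n\to\infty}\,n^{1/2}\,\mathbb P_{p_c}(|C_o|\ge n)=\infty .$$

*(ii) If $d>6$, then* (S) *holds if and only if, for some $A\in(0,\infty)$,*
$$\tau_{p_c}(0,x)\sim A|x|_2^{2-d}\qquad(x\to\infty).\tag{1.1}$$

**Theorem 1.2.** *On every graph as above,* (S) *implies* (T). *Hence* (S), (V) *and* (T) *are equivalent.*

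**Remark 1.3.** (i) Part (i) of Theorem 1.1 is unconditional. In $d=6$ the predicted violation of (S) is only a factor $|\log(p_c-p)|^{2/7}$ [6], so it cannot be detected by inequalities between exponents.

(ii) We obtain no rate of divergence, and in particular not the power law expected for $d\le5$. Nor do we decide whether (S) holds for the nearest-neighbor model in $7\le d\le10$.

Hara [9] proved (1.1) for the nearest-neighbor model in $d\ge19$, using the lace expansion of [11], and pointed out that $d>6$ should suffice. It is now known for $d\ge11$ [7], and for large $L$ in $d>6$ [10]; see also [5, 18]. These proofs need a small parameter. Blanc-Renaudie [3] recently derived (1.1) without one, assuming $d>6$ and a pointwise bound of order $|x|^{2-d}$. Condition (S), in contrast, contains no spatial information.

In the other direction, mean-field behavior fails in the plane [16]. For $3\le d\le5$, hyperscaling inequalities [4, 15, 19] show that the exponents cannot *all* take their mean-field values. They leave open the possibility that (S) and (V) hold and only the spatial exponents are anomalous, and they give no contradiction in $d=6$. Theorem 1.1(i) settles both points.

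**Notation.** We write $p=1-e^{-t}$, let the bonds open at independent rate-one exponential times, and index everything by $t$. A prime on $\tau$, $\chi$ or $\square$ denotes $\partial_t$. Put $t_0=t_c/2$ and $\delta_t=t_c-t$.

The cluster of $x$, viewed as a graph, is $C_t(x)$ or $C_x$, and $d(x,y)$ is the distance in it. A superscript $S$, as in $C_x^S$ and $\tau^S$, means that the vertex set $S$ is deleted; we then say "off $S$". The set of oriented bonds leaving $C$ is $\partial C$. For disjoint sets, $A(C,C')$ is the number of bonds between them, and $A(C,C):=0$.

Our matrices are invariant under automorphisms. We put $\operatorname{tr}F=F(o,o)$ and $\langle F,G\rangle=\sum_yF(o,y)G(o,y)$, and $\|F\|_p$ is the $\ell^p$ norm of a row. Powers are matrix powers, which on $\mathbb Z^d$ are convolution powers. We set
$$Q_t=\tau_t^2,\qquad \square_t=\operatorname{tr}\tau_t^4=\|Q_t\|_2^2 .$$
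Positive constants $c$, and those implicit in $\lesssim$ and $\asymp$, may depend on the graph, on the constant in (S), and on parameters already fixed.

### 1.2. Framework of the proof

**1.2.1. Known inputs.** Conditions (S) and (V) are equivalent, by [14, Theorem 1.3] and [12, Theorem 1.1]. On nonunimodular transitive graphs all three conditions hold [13]. We therefore assume the mass-transport principle $\sum_yF(o,y)=\sum_yF(y,o)$. Then $\operatorname{tr}$ is a trace, and $\|F\|_1$ bounds the operator norm of $F$. The matrix $\tau_t$ is positive semidefinite.

Let $t_c/4\le t<t_c$. Russo's formula reads
$$\partial_t\tau^S(x,y)=\mathbb E\sum_{(u,v)\in\partial C^S_x}\tau^{S\cup C_x^S}(v,y),\qquad \tau'(x,y)=\mathbb E\,A(C_x,C_y).\tag{1.2}$$
By the Harris inequality, $\tau(x,y)\asymp\tau(x,y')$ for neighbors $y\sim y'$. We use this without comment to absorb single bonds into diagrams. The BK and tree-graph inequalities [1, 8] give the entrywise bounds
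$$\tau'\lesssim\tau^2,\qquad \mathbb E[d(o,v);v\in C_o]\le Q(o,v),\qquad \mathbb E[|C_o|;v\in C_o]\le\chi Q(o,v),\tag{1.3}$$
$$\mathbb E|C_o|^2\le\chi^3,\qquad \mathbb E[|C_o|^2;v\in C_o]\lesssim\chi^3Q(o,v)+\chi^2\tau^3(o,v).\tag{1.4}$$
The expectation bounds also hold off any set. Since $\chi_t\uparrow\infty$ and $\chi'\lesssim\chi^2$, condition (S) means $\chi_t\asymp1/\delta_t$.

For Theorem 1.1(ii) only, we use the following consequence of [3, Theorem 1.1]:

**(B)** If $d>6$ and $\tau_{p_c}(0,x)\lesssim(1+|x|)^{2-d}$, then (1.1) holds.

**1.2.2. Reduction to two propositions.**

**Proposition 1.4.** *If* (S) *holds, then $\int_0^{t_c}\square_t\,dt<\infty$.*

**Proposition 1.5.** *If* (S) *holds on $\mathbb Z^d$, then*
$$\sum_xe^{c|x|/\sqrt{\chi_t}}\,\tau_t(0,x)\lesssim\chi_t\qquad(t_0\le t<t_c).\tag{1.5}$$
*If moreover $d>6$, then $\tau_{t_c}(0,x)\lesssim(1+|x|)^{2-d}$.*

*Proof of Theorems 1.1 and 1.2, assuming the propositions.* By (1.3), $\partial_t\operatorname{tr}\tau_t^3\lesssim\square_t$. Proposition 1.4 and monotone convergence therefore give Theorem 1.2.

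Suppose (S) holds on $\mathbb Z^d$. By (1.5), half of the total mass $\chi_t^2$ of $Q_t$ lies in a ball of radius $O(\sqrt{\chi_t})$. By the Schwarz inequality,
$$\square_t\gtrsim\chi_t^{4-d/2}\asymp\delta_t^{d/2-4}.$$
This is integrable only if $d>6$, which proves (i). In (ii), Proposition 1.5 and (B) give (1.1). Conversely, (1.1) implies (T) when $d>6$, and hence (S). ∎

Proposition 1.4 is the main step, and is proved in Section 2. Proposition 1.5 is proved in Sections 3 and 4.

## 2. Proof of Proposition 1.4

### 2.1. Overview of the proof

Two adjacent clusters with many bonds between them soon merge. We show that this limits the number of such bonds, summed over all scales, for clusters that have a good chance of growing much larger. The Schwarz inequality turns this limit into a bound on $\square$. The difficulty is to show that almost all clusters have such a chance.

Let $P_t$ be the spectral projection of $\tau_t$ on $(\eta\chi_t,\infty)$, and let $\omega_t=\operatorname{tr}P_t\le1$. By (1.3),
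$$\square'\lesssim\operatorname{tr}\tau^5\le\eta\chi\square+\chi^5\omega .$$
Fix $\eta\in(0,1)$ so small that the first term contributes at most $\square_t/(4\delta_t)$. Integrating, we get
$$\square_t\lesssim\chi_t^{1/4}\Big(1+\int_{t_0}^t\chi_s^{19/4}\omega_s\,ds\Big),\qquad I(T):=1+\int_0^T\square_t\,dt\lesssim1+\int_{t_0}^T\chi_t^4\omega_t\,dt.\tag{2.1}$$

For $s\le T<t_c$ and a finite connected set $C\ni x$, define
$$\Phi_s^T(C)=\frac{\mathbb E\big[|C_T(x)|\,\big|\,C_s(x)=C\big]}{\chi_T}=\frac1{\chi_T}\Big(|C|+\sum_{z\notin C}\mathbb E_T\big[1-e^{-(T-s)A(C,K_z)}\big]\Big),\tag{2.2}$$
where $K_z$ is the cluster of $z$ off $C$. Put
$$D_T(s)=\sum_{x\sim o}\mathbb E_s\big[A(C_o,C_x)\,\Phi^T_s(C_o)\,\Phi^T_s(C_x)\big].$$

**Lemma 2.1.** $\int_0^TD_T(s)\,ds\le\Delta$.

For nonnegative invariant functions $\alpha_1,\alpha_2$ of a cluster and one of its vertices, let
$$K_s[\alpha_1,\alpha_2](x,y)=\mathbb E_s\big[A(C_x,C_y)\,\alpha_1(C_x,x)\,\alpha_2(C_y,y)\big].$$

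**Lemma 2.2.** *Suppose $\alpha_i^2\le a_iw_i$, where $a_i,w_i\ge0$ are invariant and $\sum_{u\in C}a_i(C,u)\le\Phi^T_s(C)$. Let $W_i=\sup_{S\not\ni o}\mathbb E_s\,w_i(C_o^S,o)$. Then*
$$\|K_s[\alpha_1,\alpha_2]\|_2^2\le W_1W_2\,D_T(s).$$

Next define
$$\psi_t(C,u)=\chi_t^{-1}\sum_{u'\sim u}\sum_z\tau_t^C(u',z)\le\Delta,\qquad \psi_t(C)=\sum_{u\in C}\psi_t(C,u).$$
Note that $\psi_t(C,u)$ is decreasing in $C$, and that $\sum_y\mathbb E_s[A(C_o,C_y)\mid C_o]=\chi_s\psi_s(C_o)$.

Call $C$ *$M$-active* if $\Phi_s^T(C)\ge|C|/(M\chi_s)$. We consider the condition
$$\mathbb E_s\big[\psi_s(C_o);\ C_o\text{ is not $M$-active}\big]\le\eta_1\chi_s.\tag{2.3}$$
Here $\eta_1>0$ is fixed so that $4\eta_1\int_0^t\chi_s^2\,ds\le\eta\chi_t/4$ for all $t<t_c$. For $t$ close to $t_c$, define $t^-\ge t_0$ by $\chi_{t^-}=\eta\chi_t/4$.

**Lemma 2.3.** *If $t\le T$ and (2.3) holds for all $s\in[t^-,t]$, then $\chi_t^3\omega_t\lesssim M^2\int_{t^-}^tD_T$.*

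For $T=t$ and $s\in[t^-,t]$, every cluster is $(4/\eta)$-active, by (2.2). Lemmas 2.1 and 2.3 thus give $\chi^3\omega\lesssim1$, and (2.1) gives $\square\lesssim\chi$. Consequently, for $t_c/4\le s\le R<t_c$,
$$\langle Q_s,Q_R\rangle\lesssim\square_s+\int_s^R\operatorname{tr}(\tau_s^2\tau_u^3)\,du\lesssim\square_s+\chi_s\square_s^{1/4}\int_s^R\square_u^{3/4}\,du\lesssim\chi_s.\tag{2.4}$$
The middle step uses $\operatorname{tr}(\tau_s^2\tau_u^3)\le\chi_s\operatorname{tr}(\tau_s\tau_u^3)$ and two applications of the Schwarz inequality.

The bound $\square\lesssim\chi$ misses integrability by a logarithm. To remove it, we use a single $T$ for all scales. Since $\int_t^{t_c}\chi'/\chi^2=1/\chi_t\gtrsim\delta_t$, there is $c_*>0$ such that
$$\chi_T'\ge c_*\chi_T^2\tag{2.5}$$
for a sequence of times $T\uparrow t_c$.

**Lemma 2.4.** *If (2.5) holds, then there is $M\lesssim I(T)^{1/3}$ such that (2.3) holds for all $s\ge t_0$ with $\delta_s\ge2\delta_T$.*

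*Proof of Proposition 1.4, assuming Lemmas 2.1–2.4.* In (2.1), use Lemmas 2.3 and 2.4 when $t^-\ge t_0$ and $\delta_t\ge2\delta_T$, and use $\chi^3\omega\lesssim1$ otherwise. For each $s$, the integral of $\chi_t$ over $\{t:t^-\le s\le t\}$ is bounded. Hence
$$I(T)\lesssim1+M^2\int_0^TD_T\lesssim I(T)^{2/3}.$$
Since $I(T)$ is finite, it is bounded along the sequence (2.5). ∎

### 2.2. Proofs of Lemmas 2.1–2.3

*Proof of Lemma 2.1.* We drop the superscript $T$. Let $s<s'\le T$, condition on $C_s(x)=C$, and let $S$ be disjoint from $C$. Let $B$ be the cluster of $x$ off $S$ at time $s'$. We claim that
$$\mathbb E\big[\Phi_{s'}(B)\,\big|\,C_s(x)=C\big]\le\Phi_s(C).\tag{2.6}$$
Indeed, given $B$, the bonds not touching $B$ have their original law. The bonds leaving $B$ are open at time $T$ independently, each with probability at least $1-e^{-(T-s')}$. So the conditional mean of $|C_T(x)|/\chi_T$ is at least $\Phi_{s'}(B)$, which gives (2.6).

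For $x\sim o$ let $H(s)=\mathbb E_s[\Phi_s(C_o)\Phi_s(C_x);C_o\ne C_x]$, so that $H(0)=1$. Condition on the two clusters at time $s$ being distinct sets $C\ni o$ and $C'\ni x$.

Given also $C_{s'}(o)$, disjoint from $C'$, the cluster $C_{s'}(x)$ grows off $C_{s'}(o)$. By (2.6), the mean of $\Phi_{s'}(C_{s'}(x))$ is then at most $\Phi_s(C')$.

For $C_{s'}(o)$ to be disjoint from $C'$, it must equal the cluster of $o$ off $C'$, and the $A(C,C')$ bonds between $C$ and $C'$ must stay closed. The latter event is independent of that cluster. A second use of (2.6) gives
$$H(s')\le\mathbb E_s\big[e^{-(s'-s)A(C_o,C_x)}\,\Phi_s(C_o)\Phi_s(C_x);\,C_o\ne C_x\big].$$
Thus $H$ is nonincreasing. By Fatou's lemma, $-H'(s)\ge\mathbb E_s[A(C_o,C_x)\Phi_s(C_o)\Phi_s(C_x)]$ almost everywhere. Integrate and sum over $x$. ∎

*Proof of Lemma 2.2.* By the Schwarz inequality,
$$K_s(o,y)^2\le\mathbb E\big[A(C_o,C_y)^2a_1(C_o,o)a_2(C_y,y)\big]\;\mathbb E\big[w_1(C_o,o)w_2(C_y,y);C_o\ne C_y\big].$$
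Conditioning on $C_o$ bounds the second factor by $W_1W_2$. The sum over $y$ of the first factor is at most
$$\mathbb E\Big[a_1(C_o,o)\sum_{u\in C_o}\sum_{x\sim u}A(C_u,C_x)\Phi_s^T(C_x)\Big].$$
Exchanging $o$ and $u$ by mass transport bounds this by $D_T(s)$. ∎

*Proof of Lemma 2.3.* By (V), $\mathbb E_s[|C_o|;|C_o|<\lambda\chi_s^2]\lesssim\lambda^{1/2}\chi_s$. Fix $\lambda$ so that this is at most $\eta_1\chi_s/\Delta$. Let $\alpha$ be the indicator that $C$ is $M$-active and $|C|\ge\lambda\chi_s^2$, and put $K_s=K_s[\alpha,\alpha]$. By (1.2) and (2.3),
$$\|\tau'_s-K_s\|_1\le4\eta_1\chi_s^2 .$$
Apply Lemma 2.2 with $a=\Phi_s^T(C)/|C|$ and $w=M\chi_s\mathbf 1\{|C|\ge\lambda\chi_s^2\}$. Markov's inequality gives $W\le M/\lambda$, so $\|K_s\|_2^2\lesssim M^2D_T(s)$.

Let $K=\int_{t^-}^tK_s\,ds$. Then $\|\tau_t-K\|_1\le\eta\chi_t/2$ and $\|K\|_2^2\lesssim M^2\chi_t^{-1}\int_{t^-}^tD_T$. The lemma follows from
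$$\eta\chi_t\omega_t\le\operatorname{tr}(P_t\tau_t)\le\tfrac12\eta\chi_t\omega_t+\|K\|_2\,\omega_t^{1/2}.\qquad∎$$

### 2.3. Proof of Lemma 2.4

We write $q$ for the time $s$ in the lemma. We bound $\Phi_q^T(C)$ from below by the chance that an independent long connection passes through $C$. The bound is of second-moment type, as is the one in [14, Section 2]. To obtain the exponent $1/3$, both $C$ and the connection must be restricted to regular points.

*Step 1. Regular points.* Let $\rho\in(0,1)$. Say that $u$ is *regular towards $z$* if $u\leftrightarrow z$ and, for each $i\le d(u,z)$, at least $\rho i-1$ of the first $i$ bonds of a geodesic from $u$ to $z$ are pivotal for $u\leftrightarrow z$. This does not depend on the geodesic.

A *mark* of $(x,z)$ is the endpoint nearer to $z$ of an open pivotal bond for $x\leftrightarrow z$. A mark is regular if it is regular towards $z$.

The bond of an irregular mark lies in a segment of the geodesic from $x$ to $z$ in which the density of pivotal bonds is less than $\rho$. Choose a subfamily of these segments with the same union and with overlap at most two. This shows that there are at most $2\rho\,d(x,z)$ irregular marks.

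By (1.3), the expected number of irregular marks, summed over $x$, is thus at most $2\rho\chi_t^2$. The same sum for all marks is $(e^t-1)\chi'_t$. Closing the pivotal bond shows that the sum for irregular marks equals $(e^t-1)\chi_t$ times the first expectation in (2.7), taken at time $t$. By (2.5) and mass transport, we can therefore fix $\rho$ so small that
$$\mathbb E_q\sum_{\substack{u\in C_o\text{ not regular}\\ \text{towards }o}}\psi_q(C_o,u)\le\tfrac12\eta_1\chi_q,\qquad \sum_{x,z}\mathbb P_T\big(u\text{ is a regular mark of }(x,z)\big)\gtrsim\chi_T^2.\tag{2.7}$$

*Step 2. A hitting estimate.* Define
$$G(u,v)=\chi_T^{-2}\sum_{x,z}\mathbb P_T\big(u,v\text{ are regular marks of }(x,z)\big),\qquad \mathcal E(\mu)=\sum_{u,v}\mu(u)G(u,v)\mu(v).$$
Fix a finite connected set $C$ and $\mu:C\to[0,\Delta]$, and put $\varepsilon=T-q\asymp1/\chi_q$. In a configuration at time $T$, let $X$ be the $\mu$-mass of the regular marks of $(x,z)$. Let $A_x=A(C,K_x)$, with $A_x=0$ for $x\in C$. For $L_1,L_2\ge1$,
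$$X\le L_1\mathbf 1\{X>0,\ \varepsilon A_x\le L_2\}+X^2/L_1+\varepsilon A_xX/L_2 .$$
We take expectations and sum over $x$ and $z$. The left side is $\gtrsim\chi_T^2\mu(C)$ by (2.7), and the middle term gives $\chi_T^2\mathcal E(\mu)/L_1$.

If $X>0$, every open path from $x$ to $z$ meets $C$. For $x\notin C$, the vertex $z$ is then connected off $K_x$ to the endpoint in $C$ of one of the $A_x$ bonds. So $\sum_z\mathbb P(X>0\mid K_x)\le A_x\chi_T$. For $x\in C$ the sum over $z$ is at most $\chi_T$. By (2.2), the first term contributes $O(L_1L_2\chi_T^2\Phi_q^T(C)/\varepsilon)$.

For the last term, the BK inequality gives
$$\sum_{x,z}\mathbb P_T\big(u\text{ is a mark of }(x,z),\ v\leftrightarrow x\big)\le2\chi_T^2Q_T(u,v).$$
Altogether,
$$\mu(C)\lesssim L_1L_2\chi_q\Phi_q^T(C)+\frac{\mathcal E(\mu)}{L_1}+\frac1{L_2\chi_q}\sum_{u,v\in C}Q_T(u,v).\tag{2.8}$$

*Step 3. Conclusion.* At time $q$, put $\mu_z(u)=\psi_q(C_z,u)\mathbf 1\{u\text{ is regular towards }z\}$. The following lemma is proved in Section 2.4.

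**Lemma 2.5.** $\mathbb E_q\,\mathcal E(\mu_o)\lesssim\chi_qI(T)^{1/3}$.

Apply (2.8) to $C_o$ and $\mu_o$. The mean of the last sum is at most $\chi_q\langle Q_q,Q_T\rangle\lesssim\chi_q^2$, by (2.4). Writing $I=I(T)$, we obtain
$$\mathbb E_q\big[\mu_o(C_o);\,C_o\text{ is not $M$-active}\big]\lesssim\chi_q\Big(\frac{L_1L_2}M+\frac{I^{1/3}}{L_1}+\frac1{L_2}\Big).$$
Take $L_1=L_2I^{1/3}$ and $M=L_2^3I^{1/3}$, with $L_2$ a large constant. Together with (2.7), this gives (2.3). ∎

### 2.4. Proof of Lemma 2.5

By mass transport, $\mathbb E_q\mathcal E(\mu_o)=\chi_q\langle k,G\rangle$, where
$$k(u,v)=\chi_q^{-1}\sum_z\mathbb E_q[\mu_z(u)\mu_z(v)].$$

*Step 1. Decomposition into scales.* Let $n$ run over the powers of two exceeding a large constant. Let $E_n(u,v)$ be the event that some open self-avoiding path from $u$ to $v$ has these properties:

- its length lies in $[n,4n]$;
- its first $n$ bonds form a geodesic;
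- at least $\rho n/8$ of its bonds in positions $(\rho n/4,n/2]$ are pivotal for $u\leftrightarrow v$.

Define
$$g_n(u,v)=\mathbb E_T\big[\psi_T(C_u,u)\psi_T(C_u,v);E_n(u,v)\big],$$
$$k_n(u,v)=\chi_q^{-1}\,\mathbb E_q\big[|C_u|\,\psi_q(C_u,u)\psi_q(C_u,v);E_n(u,v)\big].$$
With $J$ the adjacency matrix, we claim that
$$G\lesssim g_1+\sum_n(g_nJ+Jg_n^{\top}),\qquad k\le k_1+\sum_n(k_n+k_n^\top),\tag{2.9}$$
where $g_1$ and $k_1$ are fixed bounded matrices of finite range.

For $G$, suppose $u$ is the mark farther from $z$, and let $\{u',u\}$ and $\{v',v\}$ be the two pivotal bonds. Close them, at bounded cost. Unless $d(u,v')$ is bounded, the regularity of $u$ implies $E_n(u,v')$ with $n\le d(u,v')<2n$. Given $C_u$, the connections $x\leftrightarrow u'$ and $v\leftrightarrow z$ occur disjointly off $C_u$. Summing over $x,z,u'$ gives at most $\chi_T^2\psi_T(C_u,u)\psi_T(C_u,v')$.

For $k$, join $u$ to $v$ in a geodesic tree rooted at $z$. Suppose $u$ is the farther of the two from their branch point, at a distance in $[n,2n)$. Then the regularity of $u$ implies $E_n(u,v)$, and the sum over $z$ gives at most $|C_u|$. This proves (2.9).

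*Step 2. Bounds from the BK inequality.* Let $R$ be $q$ or $T$. A path of length at most $4n$ which is open at time $R$ is already open at time $R-1/n$ with probability bounded below. This gives
$$\|g_n\|_1\lesssim\chi_{T-1/n}\lesssim n,\qquad\|k_n\|_\infty\lesssim n^{-2}\,\square_{q-1/n}.\tag{2.10}$$
For the second bound, a vertex of $C_u$ is joined disjointly to some vertex $b$ of the path, and summing over the former cancels $\chi_q^{-1}$. There are at least $n^2$ ways to pick two more vertices on the path. The three vertices cut it into four connections, whose sum is $O(\tau^4_{q-1/n}(u,v))=O(\square_{q-1/n})$.

*Step 3. Bounds from Lemma 2.2.* We claim that
$$\|g_n\|_2\lesssim n^{-1/2}a_n,\qquad\|k_n\|_2\lesssim n^{1/2}b_n,\qquad \sum_n(a_n^2+b_n^2)\lesssim1.\tag{2.11}$$
Take $R=T$ for $g_n$ and $R=q$ for $k_n$. Let $\varepsilon=R-s\in[1/(2n),1/n]$, so that $\chi_s\lesssim n$.

Condition on a configuration at time $R$ in $E_n(u,v)$, and choose a path as in its definition. With probability bounded below, exactly one bond of the path is closed at time $s$, and it is one of the specified pivotal bonds. Then $C_s(u)$ and $C_s(v)$ are distinct, and are joined by a bond which opens in $(s,R]$. Their intrinsic radii about $u$ and $v$ are at least $r=\rho n/8$. For $C_s(v)$ this holds because it contains a geodesic segment of length $n/2$.

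Put $\alpha(C,u)=\psi_R(C,u)\mathbf 1\{\operatorname{rad}(C,u)\ge r\}$. Since $\psi_R(\cdot,u)$ is decreasing,
$$g_n\lesssim\varepsilon K_s[\alpha,\alpha],\qquad k_n\lesssim\varepsilon\chi_s^{-1}\big(K_s[\,|C|\alpha,\alpha]+K_s[\alpha,|C|\alpha]\big).\tag{2.12}$$
For the second bound, condition on the two clusters $C,C'$ and on the opening of a joining bond. The mean size at time $q$ is then at most $(|C|+|C'|)(1+\Delta\varepsilon\chi_q)$. Moreover $\chi_q^{-1}+\varepsilon\asymp\chi_s^{-1}$.

Now $\psi_R(C,u)=\chi_R^{-1}\sum_{u'\sim u}\mathbb E_R|K_{u'}|$. The Schwarz inequality gives $\alpha^2\le aw$, with
$$a(C,u)=\frac1{\chi_R}\sum_{u'\sim u}\mathbb E_R\frac{\varepsilon|K_{u'}|}{1+\varepsilon A(C,K_{u'})},$$
$$w(C,u)=\frac{\mathbf 1\{\operatorname{rad}(C,u)\ge r\}}{\varepsilon\chi_R}\sum_{u'\sim u}\mathbb E_R\big[|K_{u'}|\,(1+\varepsilon A(C,K_{u'}))\big].$$
Since $y/(1+y)\le1-e^{-y}$, formula (2.2) gives $\sum_{u\in C}a(C,u)\le\Phi_s^R(C)$. By (1.3),
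$$w(C,u)\lesssim\mathbf 1\{\operatorname{rad}(C,u)\ge r\}\Big(n+\sum_{v\in C}Q_R(u,v)\Big).$$
By Lemma A.1 and (2.4), the constant in Lemma 2.2 satisfies $W\lesssim1+n^{-1}\langle Q_s,Q_R\rangle\lesssim1$.

For the function $|C|\alpha$ we keep $a$ and replace $w$ by $|C|^2w$. By (1.4), its constant satisfies $W\lesssim n\chi_s^3+\chi_s^3\langle Q_s,Q_R\rangle\lesssim n\chi_s^3$.

Lemma 2.2 and (2.12) now give
$$\|g_n\|_2^2\lesssim n^{-2}D_T(s),\qquad\|k_n\|_2^2\lesssim D_q(s).$$
Average over $s\in[R-1/n,\,R-1/(2n)]$. These intervals do not overlap, so Lemma 2.1 gives (2.11).

*Step 4. Summation.* Include the terms $g_1,k_1$ by setting $a_1=b_1=1$, and let $N\ge1$. In the pairing of $k_m$ with $g_n$, use (2.11) if $m\le Nn$ and (2.10) otherwise. Then
$$\langle k,G\rangle\lesssim\sum_{m\le Nn}\Big(\frac mn\Big)^{1/2}b_ma_n+\sum_{m>Nn}\frac nm\cdot\frac{\square_{q-1/m}}m\lesssim N^{1/2}+\frac{I(T)}N .$$
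The last step uses Young's inequality and the monotonicity of $\square$. Take $N=I(T)^{2/3}$. ∎

## 3. Proof of the diffusive bound (1.5)

### 3.1. Overview of the proof

From now on the graph is $\mathbb Z^d$, condition (S) holds, and times lie in $[t_0,t_c)$. We write $\tau(x)=\tau(0,x)$, $|x|=|x|_\infty$ and $\hat\tau(k)=\sum_xe^{ik\cdot x}\tau(x)$.

Define $t_j$ by $\chi_{t_j}=2^j\chi_{t_0}$. The *block* $[t_j,t_{j+1})$ has length of order $2^{-j}$. A function $\epsilon(t)$ is called *summable* if it equals $\epsilon_j\ge0$ on the $j$th block and $\sum_j\epsilon_j<\infty$. Then $\int\epsilon\chi\,dt<\infty$. The symbol $\epsilon$ may denote different summable functions.

Define $\theta^\circ_s>0$ by
$$\sum_x\cosh(\theta^\circ_sx_1)\,\tau_s(x)=\tfrac32\chi_s .$$
By the usual BK iteration, $\sum_x\cosh(\theta x_1)\tau_s(x)$ is finite exactly when its restriction to the outer boundary of some box is less than one. This is an open condition on $(s,\theta)$, so $\theta^\circ_s$ exists and is continuous. Also,
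$$\sum_xe^{\theta^\circ_s|x|}\tau_s(x)\le3d\chi_s.\tag{3.1}$$
Since $\tau\le1$, this forces $\theta_s^\circ\lesssim\chi_s^{-1/d}$. With $\beta=1/(2d)$, we regularize $\theta^\circ$ by setting
$$\theta_t=\min_{t_0\le s\le t}\theta_s^\circ\,(\chi_s/\chi_t)^\beta .$$
Then $\theta_t\le\theta_s(\chi_s/\chi_t)^\beta$ for $s\le t$. Call $t$ a *contact time* if $\theta_t=\theta^\circ_t$. Contact times accumulate at $t_c$, because $\theta_s^\circ\chi_s^\beta\to0$.

**Lemma 3.1.** *For each $N$ there is a summable $\epsilon$ with the following property. If $k\in\mathbb C^d$, $|\operatorname{Im}k|_1\le\theta_t$ and $|k|_1\le N\theta_t$, then, with $r_t(k)=\hat\tau_t(k)/\chi_t$,*
$$|\hat\tau_t'(k)-r_t(k)^2\chi'_t|\le\epsilon(t)\chi_t^2 .$$

*Proof of (1.5), assuming Lemma 3.1.* For complex $\zeta$ with $|\zeta|\le\theta_t$ we have $|r_t(\zeta e_1)-1|\le1/2$. The function
$$U_t(\zeta)=1/\hat\tau_t(\zeta e_1)-1/\chi_t$$
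is analytic and even, and vanishes at $0$. Lemma 3.1 gives $|\partial_tU_t|\le4\epsilon(t)$, and the Schwarz lemma improves this to
$$|\partial_tU_t(\zeta)|\le4\epsilon(t)|\zeta|^2/\theta_t^2.\tag{3.2}$$

Put $V_t=1/(\theta_t^2\chi_t)$. At a contact time, $U_t(i\theta_t)=-1/(3\chi_t)$. Integrating (3.2) gives
$$V_t\lesssim1+\int_{t_0}^t\epsilon(s)\chi_sV_s\,ds .$$
For general $t$, the minimum defining $\theta_t$ is attained at a contact time $s$, and $V_t=V_s(\chi_s/\chi_t)^{1-2\beta}\le V_s$. So the inequality holds for all $t$. By Gronwall's lemma $V$ is bounded, that is, $\theta_t\gtrsim\chi_t^{-1/2}$. Now (3.1) gives (1.5). ∎

To prove Lemma 3.1 we follow a connection from cluster to cluster, remembering only the last one. This approximation, and the idea that the resulting chain mixes, appear in [3] under a pointwise hypothesis in $d>6$. Here the errors must be linear in the square diagram, so that Proposition 1.4 makes them summable in any dimension.

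### 3.2. Diagrammatic estimates

Let $\tilde\tau_t(x)=e^{\theta_t|x|}\tau_t(x)$ and $\tilde Q_t=\tilde\tau_t^2$.

**Lemma 3.2.** *For $s\le v$, $\langle\tilde Q_s,\tilde Q_v\rangle\le\epsilon(s)\chi_s$. Also, $\sup_{t,x}\tilde\tau^3_t(x)<\infty$.*

*Proof.* Fix $t$ and put $f_s=e^{\theta_t|x|}\tau_s$ for $s\le t$. Then $f_s\le\tilde\tau_s$, $\|f_s\|_1\lesssim\chi_s$ and $\partial_sf_s\lesssim f_s^2$. The derivation of the first bound in (2.1) therefore applies to $f_s^4(0)$. In it, $\omega_s$ becomes the measure of $\{k:|\hat f_s(k)|>\eta'\chi_s\}$, for a small fixed $\eta'$.

Suppose $\chi_s\le2^{-1/\beta}\chi_t$, so that $2\theta_t\le\theta_s^\circ$. By (3.1), the part of $f_s$ on $\{\theta_t|x|>\ell\}$ has mass at most $\eta'\chi_s/2$, for a large constant $\ell$. The rest is at most $e^\ell\tau_s$. By Parseval's identity, the measure in question is $O(\square_s/\chi_s^4)$.

The remaining times $s$ fill a bounded number of blocks, during which $f_s^4(0)$ grows by a bounded factor. Thus
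$$\|\tilde Q_t\|_2^2\lesssim\chi_t^{1/4}\Big(1+\int_{t_0}^t\chi_s^{3/4}\,\square_s\,ds\Big)\le\epsilon(t)\chi_t,$$
where $\epsilon$ is summable by Proposition 1.4.

Since $\partial_sf_s^3(x)\lesssim\|\tilde Q_s\|_2^2$, the second assertion follows. For the first, use $\tilde Q_v\lesssim\tilde Q_s+\int_s^v\tilde\tau_u^3\,du$. Hölder's inequality in Fourier space gives, for $s$ in the $j$th block,
$$\langle\tilde Q_s,\tilde Q_v\rangle\lesssim\chi_s\sum_{i\ge j}2^{-(i-j)/4}\epsilon_j^{1/4}\epsilon_i^{3/4}.$$
The last sum is summable in $j$. ∎

For finite sets $Z,B\subset\mathbb Z^d$, define
$$g_t^k(Z,B)=\sum_xe^{ik\cdot x}\,\tau_t^{B\cup(Z+x)}(0,x),\qquad h_t^k(B)=g_t^k(\varnothing,B).$$
Then $g^k(Z,\varnothing)=h^{-k}(Z)$. For a function $f$ on finite sets, let
$$L_t^kf(B)=\mathbb E_t\sum_{(u,v)\in\partial C_0^B}e^{ik\cdot v}f(C_0^B-v).$$
We omit $k$ when it is zero. Write $\kappa(B)=\sum_{w\in B}\kappa(w)$, and define the seminorm
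$$\|f\|_t=\inf\big\{\alpha+\langle\tilde Q_t,\kappa\rangle:\ \alpha\ge0,\ \kappa\ge0,\ |f(B)|\le\alpha+\kappa(B)\text{ for all }B\big\}.$$
It satisfies $|f(\varnothing)|\le\|f\|_t\le\sup|f|$. Time integrals of these seminorms may be read as upper integrals.

If $|\operatorname{Im}k|_1\le\theta_t$, then $|e^{ik\cdot x}-1|\lesssim(|k|_1/\theta_t)e^{\theta_t|x|}$. The tree-graph inequality for $\mathbb P(u,w\in C_0^B)$ then yields
$$|L_tf(B)|\lesssim h_t(B)\|f\|_t,\qquad|L^k_tf|\lesssim\chi_t\|f\|_t,\qquad|(L^k_t-L_t)f|\lesssim\frac{|k|_1}{\theta_t}\chi_t\|f\|_t.\tag{3.3}$$
In the first bound, the line from $0$ to the branch point is kept off $B$.

**Lemma 3.3.** *With $L^k_t$ acting on the variable $B$,*
$$\partial_tg_t^k=L_t^kg_t^k+\sum_xe^{ik\cdot x}\pi_t(x),\qquad\sum_xe^{\theta_t|x|}|\pi_t(x)|\lesssim\chi_t\big(\tilde Q_t(Z)+\tilde Q_t(B)\big).$$

*Proof.* Let $S=B\cup(Z+x)$. By (1.2), $\pi_t(x)$ is the sum over $u\sim v$ of the expectation of
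$$\mathbf 1\{u\in C_0^S\}\,\tau^{S\cup C_0^S}(v,x)-\mathbf 1\{u\in C_0^B\}\,\tau^{(Z+x)\cup C_0^B}(v,x).$$
In absolute value this is at most
$$\mathbf 1\{u\in C^B_0\setminus C_0^S\}\,\tau(v,x)+\mathbf 1\{u\in C_0^S\}\sum_{w\in B\cup(C_0^B\setminus C_0^S)}\tau(v,w)\tau(w,x).$$
In the first term the path from $0$ to $u$ visits $Z+x$, so its weighted sum is $O(\chi\tilde Q(Z))$. The terms with $w\in B$ give $O(\chi\tilde Q(B))$. For the rest,
$$\mathbb P(u\in C_0^S,\ w\in C_0^B\setminus C_0^S)\le\sum_{a\in Z+x}\sum_b\tau(0,b)\tau(b,u)\tau(b,a)\tau(a,w).$$
Distribute the weight along $0,b,u,v,w,x$. The line from $0$ to $b$ gives $O(\chi)$. The three lines from $a$ to $w$ through $b,u,v$ give $O(1)$, by Lemma 3.2. The last two lines give $\tilde Q(Z)$. ∎

With $c_1$ a large constant and $\epsilon$ from Lemma 3.2, we collect the errors in
$$e_t^Z(B)=c_1\Big(1+\int_{t_0}^t\chi_s\big(\tilde Q_s(Z)+\tilde Q_s(B)\big)ds\Big),$$
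$$E_j(Z)=2^{-j}\Big(1+\int_{t_0}^{t_{j+1}}\chi_s\big(\tilde Q_s(Z)+\epsilon(s)\chi_s\big)ds\Big).$$
By Lemma 3.2,
$$\|e_t^Z\|_t+\square_t\lesssim\chi_tE_j(Z)\quad(t_j\le t<t_{j+1}),\qquad\sum_j\sup_{v\ge t_j}\|E_j\|_v<\infty,\tag{3.4}$$
where the last seminorm is taken in the variable $Z$. In particular $\int\|e^\varnothing_t\|_t\,dt<\infty$.

**Lemma 3.4.** *Suppose $w_t$ is bounded on compact time intervals, $R_t\ge0$, and $|w_t|\le R_t+\int_s^tL_v|w_v|\,dv$ for $t\ge s$. Then*
$$\|w_t\|_t\lesssim\|R_t\|_t+\chi_t\int_s^t\|R_v\|_v\,dv .$$

*Proof.* Let $F=h+e^\varnothing$. By Lemma 3.3 and (3.3), $\partial_tF\ge Lh\ge LF-c\|e^\varnothing\|h$. Let $m$ solve $\partial_tm=c(m\|e^\varnothing\|+\|R\|)$ with $m_s=0$. Then $m_t\lesssim\int_s^t\|R_v\|_v\,dv$ and $\partial_t(mF)\ge L(mF+R)$. Gronwall's lemma, applied to the supremum of $(|w|-R-mF)^+$, gives $|w|\le R+mF$. Finally, $\|F_t\|_t\lesssim\chi_t$. ∎

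### 3.3. Mixing

The next lemma adapts the local modification of [1].

**Lemma 3.5.** *Let $s\le v$ lie in one block. Suppose $0\le f\le M$, that $f(B)=0$ when $0\in B$, and that $|f(B\cup\{w\})-f(B)|\le2\chi_s\tau_s(w)$. For every $\eta>0$ there is $c_\eta>0$ such that*
$$L_vL_sf(B)\ge c_\eta\,h_v(B)\,\big[L_sf(\varnothing)-\eta\chi_sM-c_\eta^{-1}\chi_s\square_v\big]^+ .$$

*Proof.* Let $F=L_sf$ and $z=\ell e_1$. If $K$ is the cluster of $y$ off a set $C$ at time $s$, then
$$F(C-y)=\mathbb E\sum_{x\in K}\sum_{x'\sim x}f(K-x').$$

Let $u\in C$ with $u+z\notin C$. On the straight path from $u$ to $u+z$, let $u'$ be the vertex following the last visit to $C$. Force the segment from $u'$ to $u+z$ to be open, which costs a factor $c_\ell$. The cluster of $u'$ off $C$ then contains the former cluster $K$ of $u+z$.

Each added vertex was connected to the segment, disjointly from $K$. By the BK inequality and the assumption on $f$, the added vertices lower the mean of the sum by $O(\ell\chi_s\sup\tau^3)=O(\ell\chi_s)$. Each bond of $\partial C$ arises from at most $\ell$ vertices $u$. Hence
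$$\sum_{(x,u')\in\partial C}F(C-u')\ge c_\ell\sum_{u\in C}\big[F(C-u-z)-c\ell\chi_s\big].$$
The terms with $u+z\in C$ are negative and may be included.

Next, compare the cluster $K$ of $0$ with the cluster $K^S$ off a set $S$. We have $\mathbb E|K\setminus K^S|\le\chi_s\tau_s(S)$. The last diagram in the proof of Lemma 3.3 gives
$$\mathbb E\sum_{x\in K^S}\sum_{w\in K\setminus K^S}\tau_s(w-x)\lesssim Q_s(S).$$
Therefore $F(S)\ge F(\varnothing)-c\chi_sM\tau_s(S)-c\chi_sQ_s(S)$.

Finally take $C=C_0^B$ at time $v$, and $S=C-u-z$. The tree-graph inequality gives
$$\mathbb E\sum_{u\in C}\tau_s(S)\le h_v(B)\,\tau_v^3(z),\qquad\mathbb E\sum_{u\in C}Q_s(S)\le h_v(B)\,\square_v .$$
For any $t<t_c$ we have $\tau_{t_c}^3(z)\le\tau_t^3(z)+c\int_t^{t_c}\square$. By Proposition 1.4, $\tau_v^3(z)$ is thus as small as we wish for large $\ell$, uniformly in $v$. Since $L_vL_sf\ge0$, the lemma follows. ∎

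Fix $Z$, and drop it from the notation for $g$, $e$ and $E_j$.

**Lemma 3.6.** *There is $\lambda<1$, independent of $Z$, and there are $a_j\in[0,1]$ such that, with $\hat E_j=\sum_{i\le j}\lambda^{j-i}E_i$,*
$$|a_{j+1}-a_j|\lesssim\hat E_j,\qquad\|g_v-a_jh_v\|_v\lesssim\chi_v\hat E_j\quad(t_j\le v<t_{j+1}).$$

*Proof.* We construct $0\le a_j\le b_j\le1$ such that $a_jh-e\le g\le b_jh+e$ at time $t_j$. Since $0\le g\le h$, we can start with $a_0=0$ and $b_0=1$.

Write $a,b,E$ for $a_j,b_j,E_j$, and put $u=g-ah$ and $\bar u=bh-g$. On the block, the values of $\chi_v$ are comparable. So are those of $h_v(B)$, because $\partial_vh\lesssim\chi h$.

By Lemma 3.3, $u_v\ge-e_v+\int_{t_j}^vL_su_s\,ds$. Apply Gronwall's lemma to the supremum of $(u+e)^-$, using (3.3) and (3.4). This gives
$$\|u_v^-\|_v\lesssim\chi E,\qquad\text{and likewise}\qquad\|\bar u^-_v\|_v\lesssim\chi E.\tag{3.5}$$

Put $f=\min\{u^+,(b-a)h\}$ and $\bar f=(b-a)h-f$, so that $0\le\bar f\le\bar u^+$. By (3.5) and (3.3),
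$$u_v\ge-e_v-cEh_v+\int_{t_j}^vL_sf_s\,ds .$$
Substituting this into the integral inequality for $u$, we obtain at time $t_{j+1}$
$$u\ge-e-cEh+\iint_{t_j<s<v<t_{j+1}}L_vL_sf_s\,ds\,dv .$$
The same holds for $\bar u$ and $\bar f$.

By the BK inequality, adding $w$ to $B$ changes $g_s$ and $h_s$ by at most $\chi_s\tau_s(w)$. So Lemma 3.5 applies to $f_s$ and $\bar f_s$, with $M=(b-a)\chi_s$. Let $Y=\iint L_sf_s(\varnothing)$ and $\bar Y=\iint L_s\bar f_s(\varnothing)$. Since $L_sh_s(\varnothing)=\chi_s'$,
$$Y+\bar Y=(b-a)\int_{t_j}^{t_{j+1}}(\chi_v-\chi_{t_j})\,dv\asymp b-a .$$
The lower bound holds because $\chi'\lesssim\chi^2$. Taking $\eta$ small in Lemma 3.5, we may thus set
$$a_{j+1}=a+c_2\big[Y-\tfrac14(Y+\bar Y)\big]^+-cE,\qquad b_{j+1}=b-c_2\big[\bar Y-\tfrac14(Y+\bar Y)\big]^++cE .$$
Here $c_2>0$ is small enough that $a_{j+1}\le b_{j+1}$. We truncate both to $[0,1]$, which is allowed since $0\le g\le h$.

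It follows that $b_{j+1}-a_{j+1}\le\lambda(b_j-a_j)+cE_j$ for some $\lambda<1$. As $E_0\ge1$, we get $b_j-a_j\lesssim\hat E_j$, and the first assertion follows. The second follows from (3.5) and $u+\bar u=(b-a)h$. ∎

### 3.4. Proof of Lemma 3.1

Let $t$ lie in the $J$th block. For $s\le t$ put
$$u_s^k=g_s^k-a_Jh_s^k,\qquad w_s=u_s^k-u_s^0,\qquad\rho_s=|k|_1/\theta_s\le N(\chi_s/\chi_t)^\beta .$$
By Lemma 3.6, $\|u_s^0\|_s\lesssim\chi_s\sum_{i=j}^J\hat E_i$ on the $j$th block.

We have $L^ku^k-Lu^0=Lw+(L^k-L)u^k$, and $\rho_s$ is increasing. By Lemma 3.3 and (3.3), Lemma 3.4 therefore applies to $w$ on $[t_0,t]$, with
$$R_v=c\rho_ve_v+c\int_{t_0}^v\rho_s\chi_s\big(\|u_s^0\|_s+\|w_s\|_s\big)ds .$$
For $n_v=\|w_v\|_v/\chi_v$ it gives
$$n_v\lesssim E_J^*+\int_{t_0}^v\rho_s\chi_sn_s\,ds,\qquad E_J^*:=\sum_{i\le J}2^{-\beta(J-i)}\hat E_i .$$
Since $\int_{t_0}^t\rho_s\chi_s\,ds\lesssim N$, Gronwall's lemma gives $n_t\lesssim E_J^*$.

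Evaluating $u^k_t$ and $u_t^0$ at $B=\varnothing$, we find
$$|h_t^{-k}(Z)-a_J\hat\tau_t(k)|+|h_t(Z)-a_J\chi_t|\lesssim\chi_tE_J^*(Z).$$
Eliminate $a_J$, using that $r_t$ is even and bounded, and apply (3.4). This yields
$$\sup_{v\ge t}\|h_t^k-r_t(k)h_t\|_v\le\epsilon(t)\chi_t.\tag{3.6}$$

Now let
$$H(k,l)=\sum_{u\sim v}\sum_xe^{ik\cdot u+il\cdot(x-v)}\,\mathbb P_t(0\leftrightarrow u,\ v\leftrightarrow x,\ u\nleftrightarrow v)=\mathbb E_t\sum_{(u,v)\in\partial C_0}e^{ik\cdot u}h_t^l(C_0-v).$$
The reflection $y\mapsto x-y$ shows that $H(k,l)=H(l,k)$. By (3.6) and the estimate behind (3.3),
$$H(k,k)=r_t(k)H(k,0)+O(\epsilon\chi^2),\qquad H(0,k)=r_t(k)\chi_t'+O(\epsilon\chi^2).$$
Finally, $\hat\tau_t'(k)=H(k,k)+O(|k|_1\chi^2)$ by (1.2), and $|k|_1\lesssim\chi_t^{-\beta}$ is summable over blocks. ∎

This completes the proof of (1.5), and with it the proof of Theorem 1.1(i).

## 4. Proof of the pointwise bound in Proposition 1.5

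*Step 1. The diffusion constant is positive.* Let $X$ have law $\tau_t/\chi_t$ under $\mathrm E_t$, and put
$$\sigma_t^2=\tfrac12\partial_\zeta^2U_t(0)=\mathrm E_tX_1^2/(2\chi_t).$$
By (3.2), $|\partial_t\sigma_t^2|\le4\epsilon(t)\chi_tV_t$. Hence $\sigma_t^2$ converges to a limit $\sigma^2$.

Since $V$ is bounded and decreases between contact times, there are contact times $t$ arbitrarily near $t_c$ with $V_t\ge\frac12\sup_{u\ge t}V_u$. For such $t$, define $s$ by $\chi_s=2^{-1/\beta}\chi_t$. By (3.2), $U_s(i\theta_t)=-(1/3+o(1))/\chi_t$. Thus
$$\mathrm E_s[\cosh(\theta_tX_1)-1]\gtrsim1,\qquad\text{while}\qquad\mathrm E_s\cosh(2\theta_tX_1)\le3/2 .$$
Using $\cosh y-1\le|y|\cosh y$ and the Schwarz inequality, we get $\theta_t^2\,\mathrm E_sX_1^2\gtrsim1$. That is, $\sigma_s^2\gtrsim V_t$. On the other hand,
$$|\sigma^2-\sigma_s^2|=o\Big(\sup_{u\ge s}V_u\Big)=o(V_t).$$
Therefore $\sigma^2>0$.

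*Step 2. Decay in Fourier space.* Fix $N$. For small real $k$, define $s$ by $|k|_2^2\chi_s=N^2$. We claim that
$$r_s(k)\to(1+\sigma^2N^2)^{-1}\qquad(k\to0).\tag{4.1}$$
Consider first the earlier time $s'$ with $\chi_{s'}=\lambda\chi_s$, for small $\lambda>0$. There, (1.5) and Taylor's theorem give
$$1/\hat\tau_{s'}(k)-1/\chi_{s'}=\sigma_{s'}^2|k|_2^2+O_N(\lambda/\chi_s).$$
Since $\theta_t\gtrsim\chi_t^{-1/2}$, Lemma 3.1 applies on $[s',s]$, and the time derivative of $1/\hat\tau(k)-1/\chi$ is $O(\epsilon/r^2)$. By continuity, $1/r$ stays below $2+\sigma^2N^2$, and the total change is $o(1/\chi_s)$. Letting $k\to0$ and then $\lambda\to0$ proves (4.1).

For $t\ge s$, Lemma 3.3 gives
$$|h_t^k|\le|h_s^k|+e_t^\varnothing+\int_s^tL_v|h_v^k|\,dv .$$
By Lemma 3.4, (3.4) and (3.6), $|\hat\tau_t(k)|\lesssim\chi_t(|r_s(k)|+o(1))$. The implicit constant does not depend on $N$. So for every $\eta>0$ there are $N$ and $k_0>0$ such that
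$$|\hat\tau_t(k)|\le\eta\chi_t\qquad\text{when }N\chi_t^{-1/2}\le|k|_2\le k_0.\tag{4.2}$$

*Step 3. Return to $x$-space.* Let $\varphi$ have Fourier transform $\hat\varphi(k)=\prod_i(1-d|k_i|/k_0)^+$. Then $\varphi\ge0$ and $\varphi(0)>0$. Put $Y_t=\sum_x\varphi(x)\tau_t^{2d}(x)$. By (1.3) and (4.2),
$$\partial_tY\lesssim\int\hat\varphi\,\hat\tau^{2d+1}\,dk\lesssim\eta\chi Y+N^d\chi^{2d+1-d/2}.$$
Take $\eta$ small and integrate as in (2.1). This gives
$$\sup_x\tau_t^{2d}(x)=\tau_t^{2d}(0)\lesssim Y_t\lesssim\chi_t^{2d-d/2}.$$
In $\tau^{4d}=\tau^{2d}*\tau^{2d}$, one factor has displacement at least $|x|/2$. So (1.5) gives
$$\tau_t^{4d}(x)\lesssim\chi_t^{4d-d/2}e^{-c|x|/\sqrt{\chi_t}} .$$
Finally, integrate $\partial_t\tau^n\lesssim\tau^{n+1}$ for $n=1,\dots,4d-1$. For $x\ne0$,
$$\tau_{t_c}(x)\lesssim\sum_{n=1}^{4d-1}\tau_{t_0}^n(x)+\int_{t_0}^{t_c}\delta_s^{4d-2}\,\tau_s^{4d}(x)\,ds\lesssim e^{-c|x|}+\int_0^\infty\delta^{d/2-2}e^{-c|x|\sqrt\delta}\,d\delta\lesssim|x|^{2-d}.\qquad∎$$

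## Appendix A. The intrinsic radius

The first bound below is the argument of Kozma and Nachmias [17]. We include it to show that it uses only (V). Write $\operatorname{rad}=\max_{x\in C_o^S}d(o,x)$, with distances taken in $C_o^S$.

**Lemma A.1.** *Assume* (V). *For all $t<t_c$, all $S$ and all $r\ge1$,*
$$\mathbb P_t(\operatorname{rad}\ge r)\lesssim\frac1r,\qquad\mathbb P_t(\operatorname{rad}\ge r,\ v\in C_o^S)\lesssim\Big(\frac1r+\frac{\chi_t}{r^2}\Big)Q_t(o,v).$$

*Proof.* Let $\Gamma(r)$ be the supremum of the first probability over $S$ and $t$. Explore the cluster sphere by sphere. Given the exploration up to the sphere $\Sigma_i$, the probability of reaching distance $i+r$ is at most $|\Sigma_i|\Gamma(r)$.

If $|C_o^S|<\lambda r^2$, then $|\Sigma_i|\le\lambda r$ for some $i\in[r,2r]$. Stopping at the first such $i$ gives
$$\Gamma(3r)\le c\lambda^{-1/2}r^{-1}+\lambda r\,\Gamma(r)^2 .$$
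With $M$ large and $\lambda=1/(6M)$, induction over powers of three gives $\Gamma(r)\le M/r$ for such $r$. The first bound follows by monotonicity.

For the second bound we may assume $r\ge8$. By (1.3), the event $\{r/4\le d(o,v)<\infty\}$ has probability at most $4Q_t(o,v)/r$. For each integer $i\in[r/4,r/2]$,
$$\mathbb P\big(\operatorname{rad}\ge r,\ d(o,v)<r/4\big)\le\Gamma(r/2)\,\mathbb E\big[|\Sigma_i|;\,v\in C_o^S\big].$$
Average over $i$ and use (1.3) again. ∎
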